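\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\om}{\Omega}
\newcommand{\I}{\mathcal{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pm}{\mathcal{P}^-}
\newcommand{\Pp}{\mathcal{P}^+}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{Chord-arc domains in quasilinear free boundary problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

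\begin{abstract}
We show that the positivity set of a minimizer of $\int \Phi(\nabla u)+1_{\{u>0\}}$ in $\ree$, $n\geq1$, is locally a chord-arc domain, even near singular points of the free boundary. We assume that $\Phi$ is even and elliptic of $p$-Laplace type, and that the slopes permitted by the free boundary condition bound a convex set. This includes the $p$-th power of every smooth, uniformly convex norm, $1<p<\infty$. For the Dirichlet integral the result is due to Aguilera, Caffarelli and Spruck, and rests on the Alt-Caffarelli-Friedman formula. The rigidity supplied by that formula fails in our class, and we use a two-point maximum principle instead. The argument also applies to non-minimizing solutions.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}\label{s1}

A domain is {\it uniform} if any two of its points can be joined by a short curve which keeps away from the boundary. It is a {\it chord-arc} domain if it also has exterior Corkscrew points and an Ahlfors-David regular (ADR) boundary (see Definitions \ref{d-unif} and \ref{d-cad}). Chord-arc domains are non-tangentially accessible (NTA). Hence they support the boundary Harnack principle \cite{JK} and Sobolev extension \cite{Jo}, and their harmonic measure belongs to $A_\infty$ \cite{DJ,Sem}.

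We are concerned with the positivity set $\om=\{u>0\}$, and the free boundary $\Gamma$, of a non-negative minimizer of
\begin{equation}\label{eq-J}
J(u;B):=\int_B\big(\Phi(\nabla u)+1_{\{u>0\}}\big)\,dX,
\end{equation}
where $\Phi$ belongs to the class $\I(p,\lambda)$ of integrands of $p$-Laplace type (see Definition \ref{d-int}). Set
\[
A:=\nabla\Phi,\qquad G(\xi):=A(\xi)\cdot\xi-\Phi(\xi),\qquad K_\Phi:=\{\xi:G(\xi)\leq1\}.
\]
The Euler-Lagrange system is $\dv A(\nabla u)=0$ in $\om$, and $\nabla u\in\partial K_\Phi$ on $\Gamma$.

For $\Phi(\xi)=|\xi|^2$, the estimates of H. W. Alt and L. Caffarelli \cite{AC} show that $\Gamma$ is ADR, with Corkscrew points on both sides. Quantitative connectivity, and hence the chord-arc property, was obtained by N. Aguilera, L. Caffarelli and J. Spruck \cite{ACS}. Their theorem holds across the singular set, and its variants are a basic ingredient in the regularity theory for vectorial problems and optimal shapes \cite{CSY,MTV}. Connectivity also enters the strong maximum principle of N. Edelen, L. Spolaor and B. Velichkov \cite{ESV}. The proof in \cite{ACS} depends on the monotonicity formula of \cite{ACF1}. That formula shows that two disjointly supported non-negative subharmonic functions of linear growth leave no room, at large scales, for a common zero set.

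The estimates of \cite{AC} have been extended to quasilinear problems by H. W. Alt, L. Caffarelli and A. Friedman \cite{ACF2}; to the $p$-Laplacian by D. Danielli and A. Petrosyan \cite{DP}; and to Orlicz growth by S. Mart\'inez and N. Wolanski \cite{MW}. General uniformly convex integrands were recently studied by A. De Rosa, R. Neumayer and H. Yu \cite{DNY}. They bound the dimension of the singular set, show that there is no Weiss-type monotonicity formula in general, and announce a singular minimizer in $\mathbb{R}^3$. The work on connectivity that we know of concerns the isotropic $p$-Laplacian. M. Fotouhi and H. Shahgholian \cite{FS} take up the NTA property for a $p$-Laplace system, and obtain regularity for $p$ close to $2$. The preprint \cite{TP} treats the closely related question of two touching $p$-harmonic phases by a comparison of perimeters, and we expect that the case $\Phi(\xi)=|\xi|^p$ of Theorem \ref{t1} could also be derived from it. For anisotropic integrands, to our knowledge, it has remained open whether $\om$ is NTA, and even whether two components of $\om$ can meet at a singular point.

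We answer these questions under two structural hypotheses.

\begin{theorem}\label{t1}
Suppose that $\Phi\in\I(p,\lambda)$ is even, and that $K_\Phi$ is convex. If $u$ is a minimizer in $B(0,1)\subset\ree$ and $0\in\Gamma$, then any two points of $\om\cap B(0,r_0)$ are joined by a $C$-good curve in $\om$. If $u$ is a minimizer in $\ree$ and $\Gamma\neq\emptyset$, then $\om$ is a chord-arc domain. The constants $r_0$ and $C$, and the chord-arc constants, depend only on $n$, $p$ and $\lambda$.
\end{theorem}

The convexity hypothesis is automatic if $\Phi$ is $p$-homogeneous, since then $G=(p-1)\Phi$. It is also automatic if $\Phi$ is a function of a norm, since then $K_\Phi$ is a ball for that norm.

Minimality is used only to obtain the standard estimates. Theorem \ref{t1} follows from a result on Lipschitz, non-degenerate viscosity solutions of
\[
\dv A(\nabla u)=0\ \text{ in }\om,\qquad \nabla u\in\partial K\ \text{ on }\Gamma,
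\]
where $K$ need not be related to $\Phi$, and an error $\eps$ is allowed in the boundary condition (see Definition \ref{d-sol}).

\begin{theorem}\label{t2}
Given $n,p,\lambda$ and $M$, there are positive constants $\eps$, $r_0$ and $C$ with the following property. Let $K=-K$ be convex, and let $\Phi\in\I(p,\lambda)$ satisfy
\begin{equation}\label{eq-even}
|\Phi(\xi)-\Phi(-\xi)|\leq\eps|\xi|^p,\qquad \xi\in\ree.
\end{equation}
Let $u$ be an $(M,\eps)$-solution for $(\Phi,K)$ in $B(0,1)$, with $0\in\Gamma$, which satisfies the $M$-exterior Corkscrew condition. Then any two points of $\om\cap B(0,r_0)$ are joined by a $C$-good curve in $\om$.
\end{theorem}

In particular, Theorem \ref{t1} remains true if \eqref{eq-even} holds and $(1-\eps)K\subset K_\Phi\subset(1+\eps)K$ for some convex $K=-K$, with $\eps=\eps(n,p,\lambda)$.

Convexity cannot be omitted from Theorem \ref{t2}. Indeed, for a certain $\Phi$ satisfying the hypotheses of Theorem \ref{t1}, we shall exhibit two positive solutions of linear growth whose supports are separated by an open cone. Thus the mechanism of \cite{ACS} is not available here, and the free boundary condition has to be used. We do not know whether, for minimizers, the hypotheses of evenness and convexity can be dropped altogether.

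For entire solutions, Theorem \ref{t2} has a converse.

\begin{theorem}\label{t3}
Let $\Phi\in\I(p,\lambda)$ be even, let $K=-K$ be convex, and let $u\not\equiv0$ be an $(M,0)$-solution for $(\Phi,K)$ in $\ree$. The following are equivalent:
\begin{enumerate}
\item $\om$ satisfies the exterior Corkscrew condition.
\item $\om$ is a uniform domain.
\item $\om$ is a chord-arc domain.
\end{enumerate}
\end{theorem}

By compactness, Theorem \ref{t2} reduces to the connectedness of $\om$ for entire solutions. To prove the latter, we maximize $(u(X)+u(Y))/|X-Y|$ over all entire solutions, and over all $X$ and $Y$ in different components. The convexity of $K$ keeps an extremal pair off the free boundary. The evenness of $\Phi$ then allows us to slide the pair in any direction, which is absurd. This is in the spirit of T. Frankel's theorem on minimal hypersurfaces \cite{Fr}, and of the two-point estimates surveyed by B. Andrews \cite{An}.

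Section \ref{s2} contains definitions and background. We prove Theorem \ref{t2} in Section \ref{s3}, and Theorems \ref{t1} and \ref{t3} in Section \ref{s4}. The example is in Section \ref{s5}. An appendix gives the standard estimates for minimizers in the generality that we need.

\section{Preliminaries}\label{s2}

\subsection{Notation and conventions}

\begin{list}{$\bullet$}{\leftmargin=0.4cm \itemsep=0.15cm}
\item Unless we indicate otherwise, the positive constants $c$, $C$, and those implicit in $\lesssim$ and $\approx$, depend only on $n$, $p$, $\lambda$ and $M$.

\item $B(X,r)$ is an open ball in $\ree$, and $U$ denotes either an open ball or $\ree$. We write $H^n$ for $n$-dimensional Hausdorff measure.

\item For a continuous $u:U\to[0,\infty)$, we set $\om:=\{X\in U:u(X)>0\}$, $\Gamma:=U\cap\partial\om$, and $\delta(X):=\dist(X,\ree\setminus\om)$. For a sequence $u_k$ we write $\om_k$ and $\Gamma_k$.

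\item A {\it rescaling} of $u$ centered at $X$ is a function $u(X+r\,\cdot)/r$, with $r>0$. Limits of functions are locally uniform, and limits of compact sets are in the Hausdorff distance.

\item For a symmetric matrix $S$, we let $\Pm(S)$ and $\Pp(S)$ be the minimum and the maximum of $\operatorname{tr}(aS)$ over symmetric matrices $a$ with eigenvalues in $[\lambda,\lambda^{-1}]$.
\end{list}

\subsection{Some definitions}

\begin{definition}[\bf Uniform domain]\label{d-unif}
A curve $\gamma\subset\om$ from $X$ to $Y$ is {\it $C$-good} if its length is at most $C|X-Y|$, and $\dist(Z,\{X,Y\})\leq C\delta(Z)$ for all $Z\in\gamma$. The open set $\om$ is a {\it uniform domain} if, for some $C$, every pair of its points is joined by such a curve.
\end{definition}

This is equivalent to the interior Corkscrew and Harnack Chain conditions of \cite{JK}; see \cite[Section 2 and Appendix A]{AHMNT}.

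\begin{definition}[\bf Exterior Corkscrew condition]\label{d-cork}
We say that $u$, or $\om$, satisfies the {\it $M$-exterior Corkscrew condition} if every ball $B(x,r)\subset U$ with $x\in\Gamma$ contains a ball of radius $r/M$ which is disjoint from $\om$.
\end{definition}

\begin{definition}[\bf Chord-arc domain]\label{d-cad}
Let $U=\ree$. A uniform domain $\om$ with unbounded boundary is a {\it chord-arc domain} if it satisfies the exterior Corkscrew condition and $\Gamma$ is ADR, that is, $H^n(\Gamma\cap B(x,r))\approx r^n$ for all $x\in\Gamma$ and $r>0$.
\end{definition}

\begin{definition}[\bf Integrands and minimizers]\label{d-int}
Let $1<p<\infty$ and $0<\lambda\leq1$. The class $\I(p,\lambda)$ consists of the functions $\Phi\in C^1(\ree)$ with $\Phi(0)=0$ and $A(0)=0$, such that for $\xi\neq\zeta$
\begin{equation}\label{eq-str}
\begin{split}
(A(\xi)-A(\zeta))\cdot(\xi-\zeta)&\geq\lambda\,(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2,\\
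|A(\xi)-A(\zeta)|&\leq\lambda^{-1}(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|.
\end{split}
\end{equation}
Weak solutions of $\dv A(\nabla v)=0$ are called {\it $A$-harmonic}. A non-negative $u\in W^{1,p}_{\rm loc}(U)$ is a {\it minimizer} if $J(u;B)\leq J(u+\varphi;B)$ for all balls $B\Subset U$ and all $\varphi\in W^{1,p}_0(B)$.
\end{definition}

The class $\I(p,\lambda)$ is compact in $C^1_{\rm loc}$. For $p=2$ and a suitable $\lambda$, it contains the integrands of \cite{DNY}.

\begin{definition}[\bf Solutions]\label{d-sol}
Let $M\geq1$ and $0\leq\eps<1$, and let $K$ be compact, with $B(0,1/M)\subset K\subset\overline{B(0,M)}$. A function $u:U\to[0,\infty)$ is an {\it $(M,\eps)$-solution for $(\Phi,K)$} if the following hold.
\begin{enumerate}\itemsep=0.1cm
\item[(a)] $u$ is $M$-Lipschitz in $U$, and $A$-harmonic in $\om$.
\item[(b)] $u\geq\delta/M$ in $\om$.
\item[(c)] Let $x\in\Gamma$, and let $\psi$ be $C^2$ near $x$, with $\psi(x)=0$ and $\nabla\psi(x)\neq0$. If $\psi\leq u$ near $x$ and $\Pm(\nabla^2\psi(x))>0$, then $\nabla\psi(x)\in(1+\eps)K$. If $u\leq\psi^+$ near $x$ and $\Pp(\nabla^2\psi(x))<0$, then $\nabla\psi(x)\notin(1-\eps)\inte K$.
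\end{enumerate}
\end{definition}

Condition (c) is implied by the usual viscosity formulation of $\nabla u\in\partial K$. All of these notions are invariant under rescaling.

\subsection{$A$-harmonic functions}\label{ss-A}

Besides the comparison principle, we use three known facts.

First, if $v\geq0$ in $B(X,r)$, and either $v$ or $-v$ is $A$-harmonic there, then Harnack's inequality \cite{Ser} gives $\sup_{B(X,tr)}v\leq C_t\inf_{B(X,tr)}v$ for $0<t<1$.

Second, there is $\alpha>0$ such that every $A$-harmonic $v$ in $B(X,r)$ satisfies
\begin{equation}\label{eq-c1a}
r\,\|\nabla v\|_{L^\infty(B(X,r/2))}+r^{1+\alpha}[\nabla v]_{C^\alpha(B(X,r/2))}\leq C\osc_{B(X,r)}v.
\end{equation}
See \cite{DiB,To}. (The differentiability of $A$ assumed there does not enter the constants, and is removed by mollifying $\Phi$.) Thus, if $\Phi_k\to\Phi$ and $A_k$-harmonic functions $v_k$ converge to $v$, then they converge in $C^1_{\rm loc}$, and $v$ is $A$-harmonic.

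Third, if $\psi\in C^2$ and $\nabla\psi\neq0$, then $A(\nabla\psi)$ is locally Lipschitz, and
\begin{equation}\label{eq-pucci}
\Pm(\nabla^2\psi)\leq(2|\nabla\psi|)^{2-p}\dv A(\nabla\psi)\leq\Pp(\nabla^2\psi)\qquad\text{a.e.}
\end{equation}
This follows from \eqref{eq-str} by mollifying $A$. By comparison, such a $\psi$ cannot touch an $A$-harmonic function from below at a point where $\Pm(\nabla^2\psi)>0$, or from above at a point where $\Pp(\nabla^2\psi)<0$.

We need a strong comparison principle only away from critical points.

\begin{lemma}\label{l-smp}
Let $v$ and $w$ be $A$-harmonic near $X$, with $\nabla v(X)\neq0$. Let $f$ be either $v-w$ or a directional derivative $\partial_ev$. If $f$ has a local maximum at $X$, then $f$ is constant near $X$.
\end{lemma}

\begin{proof}
If $f=v-w$, then $\nabla w(X)=\nabla v(X)$. In a small ball $B$ centered at $X$, the divergence free field $b=A(\nabla v)-A(\nabla w)$ therefore satisfies $b\cdot\nabla f\geq c|\nabla f|^2$ and $|b|\leq C|\nabla f|$, with constants which also depend on $|\nabla v(X)|$. So Harnack's inequality \cite{Ser} applies to $\sup_Bf-f$, which vanishes at $X$.

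In the same way, Harnack's inequality holds for $\sup_Bf_t-f_t$, uniformly for small $t$, where $f_t=(v(\cdot+te)-v)/t$. Letting $t\to0$ gives the case $f=\partial_ev$.
\end{proof}

The next lemma is L. Caffarelli's polygonal argument; see \cite[Chapter 1]{CS}.

\begin{lemma}\label{l-growth}
Suppose that $u$ satisfies {\rm(a)} and {\rm(b)}, that $X\in\om$, and that $B(X,2r)\subset U$. Then the component of $\om$ containing $X$ has a point $Y$ with $|Y-X|\leq r$ and $\delta(Y)\geq cr$. In particular, $u(Y)\gtrsim r$.
\end{lemma}

\begin{proof}
Let $Z\in\om$ be such that $\overline{B(Z,\delta(Z))}\subset U$, and let $m$ be the maximum of $u$ on this ball. Its boundary contains a point $z\in\Gamma$. The point $Z'$ of the segment $[z,Z]$ at distance $\delta(Z)/(2M^2)$ from $z$ has $u(Z')\leq u(Z)/2$. By Harnack's inequality,
\[
u(Z)/2\leq m-u(Z')\leq C\,(m-u(Z)).
\]
Hence there is a point $Z^+$ in the same component, with $|Z^+-Z|\leq\delta(Z)$ and $u(Z^+)\geq(1+c_1)u(Z)$.

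Set $X_0=X$ and $X_{j+1}=X_j^+$, for as long as $\delta(X_j)<cr$. Summing a geometric series gives
\[
|X_{j+1}-X|\leq M\sum_{i\leq j}u(X_i)\lesssim u(X_j)\lesssim\delta(X_j).
\]
For small $c$, the points thus remain within distance $r$ of $X$, and each step is legitimate. The process stops because $u$ is locally bounded.
\end{proof}

In particular, there is $c_0\in(0,1)$ such that, if $x\in\Gamma$ and $B(x,2r)\subset U$, then some $Y\in B(x,r)$ has $\delta(Y)\geq c_0r$. We call $Y$ a {\it Corkscrew point} for $B(x,r)$.

\section{The proof of Theorem \ref{t2}}\label{s3}

Fix $n,p,\lambda$ and $M$. Let $\Phi\in\I(p,\lambda)$ be even, and let $K=-K$ be convex. We denote by $\G=\G(\Phi,K)$ the set of functions on $\ree$ which are limits of sequences $u_k$ of the following kind. Each $u_k$ is an $(M,\eps_k)$-solution for $(\Phi_k,K_k)$ in $U_k$, and satisfies the $M$-exterior Corkscrew condition. Here $\Phi_k\in\I(p,\lambda)$, the sets $K_k$ are convex, $\Phi_k\to\Phi$, $K_k\to K$, $\eps_k\to0$, and each compact set lies in $U_k$ for large $k$.

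The class $\G$ is invariant under rescaling. By a diagonal argument, it is closed under limits. The main step is the following.

\begin{lemma}\label{l-main}
For every $u\in\G$, the set $\om$ is connected.
\end{lemma}

We first explain how Theorem \ref{t2} follows. Set $\Lambda=10/c_0$.

\smallskip
\noindent{\it Claim: There are $\eps>0$ and $R>1$ with the following property. Let $\Phi$, $K$ and $u$ be as in Theorem \ref{t2}. Suppose that $B(X,R\rho)\subset B(0,1)$, and that
\[
\rho\leq\delta(X)\leq\Lambda\rho,\qquad \rho\leq\delta(Y),\qquad |X-Y|\leq\Lambda\rho.
\]
Then $X$ and $Y$ are joined by a curve of length at most $R\rho$, on which $\delta\geq\rho/R$.}
\smallskip

If not, take a counterexample for $\eps=1/k$ and $R=k$, and rescale it so that $X_k=0$ and $\rho=1$. For large $k$ we have $1/M\leq u_k(0)\leq M\Lambda$ and $u_k(Y_k)\geq1/M$. Along a subsequence, $\Phi_k$ tends to an even $\Phi$, $K_k$ tends to a convex $K=-K$, $Y_k\to Y$, and $u_k\to u\in\G(\Phi,K)$. By Lemma \ref{l-main}, a polygonal path joins $0$ to $Y$ in $\{u>0\}$. A fixed neighborhood of this path lies in $\om_k$, and contains $Y_k$, for all large $k$. This contradiction proves the claim.

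We now chain Corkscrew points, as in \cite[Appendix A]{AHMNT}. Let $r_0$ be small compared with $1/R$, let $X,Y\in\om\cap B(0,r_0)$, and set $d=|X-Y|$. If $\delta(X)$ or $\delta(Y)$ is at least $2d$, the segment $[X,Y]$ is a good curve.

Otherwise, let $x\in\Gamma$ be a nearest point to $X$, and let $N\geq0$ be the least integer with $2^N\delta(X)\geq d$. Then $2^N\delta(X)<2d$. Set $X_0=X$, and for $1\leq j\leq N$ let $X_j$ be a Corkscrew point for $B(x,2^j\delta(X))$. Define $Y_0,\dots,Y_{N'}$ in the same way, so that $|X_N-Y_{N'}|\leq9d$. Apply the claim to each pair $(X_j,X_{j+1})$ with $\rho=c_02^j\delta(X)$, likewise to each pair $(Y_j,Y_{j+1})$, and to $(X_N,Y_{N'})$ with $\rho=c_0d$. The curves obtained have total length at most $Cd$. On each of them, $\dist(Z,\{X,Y\})\lesssim\rho\lesssim\delta(Z)$. Their union is therefore a good curve, and Theorem \ref{t2} follows.

The proof of Lemma \ref{l-main} requires three auxiliary results. The first contains our only use of condition (c).

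\begin{lemma}\label{l-limit}
Each $u\in\G$ satisfies {\rm(a)}, {\rm(b)} and the $M$-exterior Corkscrew condition in $\ree$. If $\xi\neq0$ and the function $(\xi\cdot X)^+$ belongs to $\G$, then $\xi\in\partial K$.
\end{lemma}

\begin{proof}
Let $u_k\to u$ be as in the definition of $\G$. A closed ball in $\om$ lies in $\om_k$ for large $k$, and (a) and (b) follow. If $x\in\Gamma$ and $r>0$, then $B(x,r)$ meets $\om_k$ for large $k$. By (b), it is not contained in $\om_k$, since $u_k(x)\to0$. Thus $\dist(x,\Gamma_k)\to0$, and the exterior balls pass to the limit.

Now let $u=(\xi\cdot X)^+$. Choose coordinates $X=(X',t)$ with $\xi\cdot X=|\xi|t$, and fix $N>n/\lambda^2$.

Suppose that $\xi\notin K$. Take $0<s<1$ with $s\xi\notin K$, and set
\[
\psi=s|\xi|\,(t+Nt^2-|X'|^2),
\]
so that $\Pm(\nabla^2\psi)>0$. In a small closed ball $B$ about the origin, $\psi<u$ except at $0$, and $\nabla\psi\notin(1+\eps_k)K_k$ for large $k$. The maximum of $\psi-u_k$ over $B$ is then attained at a point $X_k\to0$, where $\psi$ minus a constant touches $u_k$ from below. By \eqref{eq-pucci}, $X_k\notin\om_k$, and by (c), $X_k\notin\Gamma_k$. So $u_k$ vanishes near $X_k$, and $\nabla\psi(X_k)=0$, which is impossible.

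Suppose next that $\xi\in\inte K$. Take $s>1$ with $s\xi\in\inte K$, and set
\[
\psi=s|\xi|\,(t-Nt^2+|X'|^2),
\]
so that $\Pp(\nabla^2\psi)<0$. If $B$ is small, then $u<\psi$ on $B\cap\{t\geq0\}$ except at $0$, and $0\neq\nabla\psi\in(1-\eps_k)\inte K_k$ in $B$ for large $k$. Let $c_k$ be the maximum of $u_k-\psi$ over $B\cap\overline{\om_k}$, attained at $X_k$. We have $\liminf c_k\geq0$, and by Lemma \ref{l-growth}, all limit points of $X_k$ lie in $\{t\geq0\}$. Hence $X_k\to0$. Now $u_k\leq(\psi+c_k)^+$ in $B$, and $u_k(X_k)=\psi(X_k)+c_k$. This contradicts \eqref{eq-pucci} if $X_k\in\om_k$, and (c) if $X_k\in\Gamma_k$.
\end{proof}

By a {\it splitting} we mean a pair $(v,w)$ of non-negative continuous functions such that $vw\equiv0$ and $u:=v+w\in\G$. We write $V=\{v>0\}$ and $W=\{w>0\}$. Each of these sets is a union of components of $\om$, and $u$ vanishes on their boundaries. Hence $v$ and $w$ are $M$-Lipschitz. Rescalings and limits of splittings are splittings, and any sequence of splittings which is bounded at one point has a convergent subsequence. By Lemma \ref{l-growth},
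\begin{equation}\label{eq-nd}
\sup_{B(X,r)}v\geq cr,\qquad X\in\overline V,\ r>0,
\end{equation}
and similarly for $w$.

\begin{lemma}\label{l-half}
{\rm(i)} If $u\in\G$ and some component of $\om$ is a half-space, then $\om$ has no other component.

{\rm(ii)} If $(v,w)$ is a splitting with $v\not\equiv0$ and $v(X)\leq(\xi\cdot X)^+$ for all $X$, then $\xi\notin\inte K$.
\end{lemma}

\begin{proof}
Let $\xi\neq0$. Consider a family $\F$ of splittings which is closed under limits, and under rescalings centered on the hyperplane $\xi^\perp$. Assume that $v=0$ on $\{\xi\cdot X\leq0\}$ for each member of $\F$, and that $v\not\equiv0$ for some member. Set
\[
\theta:=\sup\Big\{\frac{v(X)}{\xi\cdot X}:\ (v,w)\in\F,\ \xi\cdot X>0\Big\}\in(0,M/|\xi|].
\]
We assert that $v=\theta(\xi\cdot X)^+$ for some member of $\F$. To see this, take a maximizing sequence, and rescale so that each of the points $X_k$ equals $\xi$. A limit satisfies $v\leq\theta(\xi\cdot X)^+$, with equality at $X=\xi$. Within the half-space $\{\xi\cdot X>0\}$, the set where equality holds is closed, and it is open by Lemma \ref{l-smp}. The assertion follows.

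If (i) fails, translate so that the half-space is $\{\xi\cdot X<0\}$. Let $\F$ consist of all splittings with $w>0$ on this half-space. It is closed under limits by (b), and it has a member with $v\not\equiv0$. We obtain a function in $\G$ whose zero set is exactly $\xi^\perp$. This violates the exterior Corkscrew condition.

In (ii), necessarily $\xi\neq0$. Let $\F$ consist of all splittings with $v\leq(\xi\cdot X)^+$. We obtain a member with $v=\theta(\xi\cdot X)^+$, where $0<\theta\leq1$. By (i), $w\equiv0$. Lemma \ref{l-limit} gives $\theta\xi\in\partial K$, and hence $\xi\notin\inte K$.
\end{proof}

For the Laplacian, the next lemma is the familiar bound $|\nabla u|\leq1$ for entire solutions. The method of maximizing the gradient over a compact family is also standard; compare \cite[Proposition A.5]{KW} and \cite{DS1}.

\begin{lemma}\label{l-grad}
If $u\in\G$ and $\om$ is not a half-space, then $\nabla u(X)\in\inte K$ for every $X\in\om$.
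\end{lemma}

\begin{proof}
Let $e$ be a unit vector. Suppose first that $u\in\G$, and that $\partial_eu$ attains a positive maximum $L$ over $\om$, at a point $X$. By Lemma \ref{l-smp}, $\partial_eu\equiv L$ in the component $\om_0$ which contains $X$. Since $u$ increases along a ray $Y+te$, $t\geq0$, with $Y\in\om_0$, the ray never leaves $\om_0$. Thus
\[
u(Y+te)=u(Y)+Lt,\qquad \nabla u(Y+te)=\nabla u(Y).
\]
In particular, $\delta(X+te)\geq Lt/M$. By \eqref{eq-c1a}, for $Y\in\om_0$ and large $t$,
\[
|\nabla u(Y)-\nabla u(X)|=|\nabla u(Y+te)-\nabla u(X+te)|\lesssim\Big(\frac{|X-Y|}{Lt}\Big)^{\alpha}.
\]
So $u$ agrees in $\om_0$ with an affine function $\ell$. As $u=0$ on $\partial\om_0$, we have $\om_0=\{\ell>0\}$. By Lemmas \ref{l-half} (i) and \ref{l-limit}, we conclude that
\begin{equation}\label{eq-flat}
\om\text{ is a half-space, and }\nabla u(X)\in\partial K.
\end{equation}

Now let $L(e)$ be the supremum of $\partial_eu(X)$ over all $u\in\G$ and $X\in\om$, and suppose that $L(e)>0$. Rescale a maximizing sequence so that $X_k=0$ and $u_k(0)=1$. A subsequence converges to some $u\in\G$, and the convergence is in $C^1$ near $0$. So the supremum is attained, and \eqref{eq-flat} gives
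\[
L(e)\leq\max_{\xi\in K}\xi\cdot e.
\]
This also holds if $L(e)\leq0$. Since $K$ is convex, $\nabla u(X)\in K$ for all $u\in\G$ and $X\in\om$. If $\nabla u(X)\in\partial K$, let $e$ be an outer normal to $K$ at that point. Then $\partial_eu$ has a positive maximum at $X$, and $\om$ is a half-space by \eqref{eq-flat}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l-main}]
If the lemma is false, there is a splitting for which both $V$ and $W$ are non-empty. Set
\[
m:=\sup\Big\{\frac{v(X)+w(Y)}{|X-Y|}:\ (v,w)\text{ is a splitting},\ X\in V,\ Y\in W\Big\}.
\]
Since $v(Y)=w(X)=0$ for such points, $0<m\leq2M$. By continuity, every splitting satisfies
\begin{equation}\label{eq-two}
v(X)+w(Y)\leq m|X-Y|,\qquad X\in\overline V,\ Y\in\overline W.
\end{equation}
Rescale a maximizing sequence so that $X_k=0$ and $|Y_k|=1$. In the limit we obtain a splitting $(v,w)$ and a unit vector $h$ with $v(0)+w(h)=m$. By \eqref{eq-nd}, $0\in\overline V$ and $h\in\overline W$. In particular, $\om=V\cup W$ is disconnected. The set
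\[
E:=\big\{X\in\overline V:\ X+h\in\overline W,\ v(X)+w(X+h)=m\big\}
\]
is closed and non-empty. It is not all of $\ree$, because it misses $W$. We shall reach a contradiction by showing that $E$ is open.

Let $X\in E$ and $Y=X+h$. We first show that $v(X)$ and $w(Y)$ are both positive. Their sum is $m$, so by symmetry it is enough to exclude the case $v(X)=0$, $w(Y)=m$. In that case, set $\xi:=-\nabla w(Y)$. By Lemma \ref{l-grad} and the symmetry of $K$, we have $\xi\in\inte K$. If $Z$ is small and $X+Z\in V$, then \eqref{eq-two} gives
\[
v(X+Z)\leq m-w(Y+Z)=\xi\cdot Z+o(|Z|).
\]
Both $v$ and $w$ vanish at $X\in\partial V$. So we may rescale at $X$, and pass to a limit along a sequence of radii tending to $0$. We obtain a splitting $(v_0,w_0)$ with $v_0(Z)\leq(\xi\cdot Z)^+$, and $v_0\not\equiv0$ by \eqref{eq-nd}. This contradicts Lemma \ref{l-half} (ii).

Thus $X\in V$ and $Y\in W$. By \eqref{eq-two}, the function $v-m|\cdot-Y|$ has a local maximum at $X$, so that
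\[
\nabla v(X)=-mh\neq0.
\]
Since $\Phi$ is even, $\widetilde w:=-w(\cdot+h)$ is $A$-harmonic near $X$. By \eqref{eq-two} again, $v-\widetilde w$ has a local maximum at $X$, equal to $m$. Lemma \ref{l-smp} shows that $v-\widetilde w\equiv m$ near $X$. Hence $E$ is open.
\end{proof}

\section{The proofs of Theorems \ref{t1} and \ref{t3}}\label{s4}

\begin{proof}[Proof of Theorem \ref{t1}]
By Lemma \ref{l-min} below, $u$ is an $(M,0)$-solution for $(\Phi,K_\Phi)$ in $B(0,1/10)$, and satisfies the $M$-exterior Corkscrew condition there, with $M=M(n,p,\lambda)$. The first statement follows from Theorem \ref{t2}, after rescaling. For a minimizer in $\ree$, we apply these facts, and Lemma \ref{l-adr}, in arbitrarily large balls centered on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
By (b), $\Gamma\neq\emptyset$, and by Lemma \ref{l-adr}, $\Gamma$ is ADR and unbounded. So it suffices to show that (1) and (2) are equivalent. Theorem \ref{t2}, applied in large balls, shows that (1) implies (2).

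For the converse we use the observation of \cite[Lemma 4.1]{AHMNT} that a uniform domain cannot occupy both sides of a flat piece of its boundary. Assume (2). Since $u\approx\delta$ in $\om$, good curves give a constant $C_1$ such that
\begin{equation}\label{eq-U}
\begin{gathered}
\text{any $X,Y\in\om$ are joined by a curve of length at most $C_1|X-Y|$}\\
\text{on which } u\geq C_1^{-1}\min\{u(X),u(Y)\}.
\end{gathered}
\end{equation}
Let $\mathcal H$ be the class of non-negative functions on $\ree$ which satisfy (a), (b) and \eqref{eq-U}, and which do not vanish identically on any ball. It is invariant under rescaling. It is also closed under limits: \eqref{eq-U} persists by the Arzel\`a-Ascoli theorem, and the last condition persists by Lemma \ref{l-growth}.

If (1) fails, there are $x_k\in\Gamma$ and $r_k>0$ such that $\om$ meets every ball of radius $r_k/k$ in $B(x_k,kr_k)$. By Lemma \ref{l-growth}, a subsequence of $u(x_k+r_k\,\cdot)/r_k$ converges to a member of $\mathcal H$. Take a ball in its positivity set which touches the free boundary, and blow up at the point of contact. By (b), we obtain a member of $\mathcal H$ which is positive on a half-space $\{\xi\cdot X>0\}$.

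Let $\theta$ be the infimum of $v(X)/(\xi\cdot X)$, over all $X$ in this half-space and all $v\in\mathcal H$ which are positive on it. By (b), $\theta>0$. As in the proof of Lemma \ref{l-half}, the infimum is attained, and Lemma \ref{l-smp} shows that the extremal function equals $\theta\,\xi\cdot X$ throughout the half-space. The half-space is then a component of its positivity set, and by \eqref{eq-U} it is the only one. So this member of $\mathcal H$ vanishes on the opposite half-space, a contradiction.
\end{proof}

\section{An example}\label{s5}

Write points of $\mathbb{R}^4$ as $X=(X',X'')\in\mathbb{R}^2\times\mathbb{R}^2$. The first Dirichlet eigenvalue of $\mathbb{S}^3\cap\{|X''|<a|X'|\}$ depends continuously on $a$. It tends to $\infty$ as $a\to0$. It tends to $0$ as $a\to\infty$, because a circle in $\mathbb{S}^3$ has zero capacity. Choose $a$ so that it equals $3$. We obtain a positive, $1$-homogeneous harmonic function $g$ in the cone $\{|X''|<a|X'|\}$, which vanishes on the boundary and depends only on $|X'|$ and $|X''|$. By Euler's identity and Hopf's lemma, $|\nabla g|\approx1$ in the cone. Extend $g$ by zero, and set
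\[
g_1(X):=g\big(X'/(2a),X''\big),\qquad Q_1(\xi):=4a^2|\xi'|^2+|\xi''|^2.
\]
Define $g_2$ and $Q_2$ by interchanging the two factors. The positivity sets of $g_1$ and $g_2$ are the cones $\{2|X''|<|X'|\}$ and $\{2|X'|<|X''|\}$. In its own cone, $g_i$ solves $\dv\nabla Q_i(\nabla g_i)=0$.

Let $\eta:\mathbb{R}\to[0,1]$ be smooth, with $\eta=0$ on $(-\infty,0]$ and $\eta=1$ on $[1,\infty)$. For small $s>0$, set
\[
\Phi(\xi):=Q_1(\xi)+\eta(s\log|\xi|)\,\big(Q_2(\xi)-Q_1(\xi)\big).
\]
Then $G=\Phi+s\,\eta'(s\log|\xi|)(Q_2-Q_1)$. The Hessians of $\Phi$ and $G$ both equal $(1-\eta)\nabla^2Q_1+\eta\nabla^2Q_2+O(s)$. Hence, if $s$ is small, $\Phi$ satisfies the hypotheses of Theorem \ref{t1}, with $p=2$.

Now let $u:=tg_1+t^{-1}g_2$, with $t>0$ so small that $|\nabla u|<1$ in the first cone and $|\nabla u|>e^{1/s}$ in the second. Then $u$ satisfies (a), (b) and the exterior Corkscrew condition, for some $M$. Yet $\om$ has two components, which meet at the origin and are separated by an open cone. So the rigidity which follows from \cite{ACF1} for the Laplacian fails for this operator.

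The values of $\nabla u$ on $\Gamma\setminus\{0\}$ form two tori, on which $|\xi'|/|\xi''|$ equals $1/2$ and $2$ respectively. Both lie on the boundary of a set $K=\{r\omega:\omega\in\mathbb{S}^3,\ 0\leq r\leq\rho(\omega)\}$, for a suitable smooth, even, positive $\rho$. With this $K$, condition (c) holds classically away from the origin. At the origin there are no test functions, because $u$ is even and homogeneous, and both $\om$ and its complement have interior points. Thus Theorem \ref{t2} is false if $K$ is merely star-shaped.

\appendix

\section{The basic estimates}

These estimates go back to \cite{AC}; see also \cite{ACF2,DP,MW,DNY}. The comparison with barriers is adapted from D. De Silva and O. Savin \cite{DS2}. Here $\Phi$ is any member of $\I(p,\lambda)$.

\begin{lemma}\label{l-adr}
Suppose that $u$ satisfies {\rm(a)} and {\rm(b)}, that $x\in\Gamma$, and that $B(x,2r)\subset U$. Let $v$ be the $A$-harmonic function in $B=B(x,r)$ with the same boundary values as $u$. Then
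\[
D:=\int_B\big(\Phi(\nabla u)-\Phi(\nabla v)\big)\,dX\gtrsim r^{n+1},\qquad H^n(\Gamma\cap B)\approx r^n.
\]
\end{lemma}

\begin{proof}
Test the equation with $\varphi\min\{1,(u-t)^+/t\}$, where $0\leq\varphi\in C_0^\infty(U)$, and let $t\to0$. This shows that $\mu:=\dv A(\nabla u)$ is a non-negative measure. It is supported on $\Gamma$, and a cut-off function gives $\mu(B)\lesssim r^n$.

We may take $r=1$. By comparison, $u\leq v\leq M$. By Lemma \ref{l-growth} and Harnack's inequality, $v\geq c$ in $B(x,1/2)$. Since $u(x)=0$ and $u$ is Lipschitz, Poincar\'e's inequality gives $\int_B|\nabla(u-v)|^p\gtrsim1$. By the equation for $v$ and \eqref{eq-str},
\begin{align*}
D&=\int_B\big(\Phi(\nabla u)-\Phi(\nabla v)-A(\nabla v)\cdot\nabla(u-v)\big)\\
&\gtrsim\int_B(|\nabla u|+|\nabla v|)^{p-2}|\nabla(u-v)|^2\gtrsim1.
\end{align*}
For $p<2$, the last step uses H\"older's inequality and the bound $\int_B|\nabla v|^p\lesssim1$. On the other hand, convexity gives
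\[
D\leq\int_BA(\nabla u)\cdot\nabla(u-v)\leq M\mu(B).
\]
Thus $\mu(B)\approx r^n$ for all balls under consideration. A standard covering argument then shows that $\mu\approx H^n|_\Gamma$.
\end{proof}

\begin{lemma}\label{l-min}
Let $u$ be a minimizer in $B(0,1)$, with $0\in\Gamma$. Then in $B(0,1/10)$ it is an $(M,0)$-solution for $(\Phi,K_\Phi)$, and satisfies the $M$-exterior Corkscrew condition, with $M=M(n,p,\lambda)$.
\end{lemma}

\begin{proof}
As a quasi-minimum of $\int(|\nabla u|^p+1)$, $u$ is continuous \cite{GG}. Hence it is $A$-harmonic in the open set $\om$. By convexity,
\begin{equation}\label{eq-young}
\Phi(\zeta)\geq A(\xi)\cdot\zeta-G(\xi),\qquad \xi,\zeta\in\ree,
\end{equation}
with equality for $\zeta=\xi$. It follows that $G\geq0$, and that $G(t\xi)-G(\xi)\geq(A(t\xi)-A(\xi))\cdot\xi$ for $t>1$. So $G(\xi)\approx|\xi|^p$, and $K_\Phi$ lies between two fixed balls about the origin.

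{\bf Step 1: Comparison from below.} Let $O\Subset B(0,1)$ be a ball or an annulus. Let $\psi\in C^2(\overline O)$ satisfy $G(\nabla\psi)\geq1$ and $\Pm(\nabla^2\psi)>0$, with $\psi\leq u$ on $\partial O$. We show that $\varphi:=(\psi-u)^+$ vanishes in $O$. Almost everywhere on $\{\varphi>0\}$,
\[
\Phi(\nabla u)+1_{\{u>0\}}-\Phi(\nabla\psi)-1\geq-A(\nabla\psi)\cdot\nabla\varphi.
\]
Where $u>0$ this follows from convexity, and where $u=0$ it is the inequality $G(\nabla\psi)\geq1$. Therefore
\[
0\geq J(u;O)-J(u+\varphi;O)\geq\int_O\varphi\,\dv A(\nabla\psi),
\]
and $\varphi=0$ by \eqref{eq-pucci}.

{\bf Step 2: Comparison from above.} Let $B\Subset B(0,1)$ be a ball, let $\psi^+$ be Lipschitz in $B$, with $u\leq\psi^+$ on $\partial B$, and set $\varphi:=(u-\psi^+)^+$. Let $\beta\geq0$. Let $b$ be a Lipschitz vector field which equals $A(\nabla\psi)$ on $\{\psi>0\}$, and which satisfies $\Phi(\zeta)+1\geq b\cdot\zeta+\beta$, for all $\zeta$, on $\{\psi\leq0\}$. Treating these two sets separately, we find that
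\begin{equation}\label{eq-above}
0\geq J(u;B)-J(u-\varphi;B)\geq-\int_B\varphi\,\dv b+\beta\,\big|B\cap\om\cap\{\psi\leq0\}\big|.
\end{equation}
In particular, if $\psi\in C^2(\overline B)$ has $0\neq\nabla\psi\in K_\Phi$ and $\Pp(\nabla^2\psi)<0$, then \eqref{eq-young} allows us to take $b=A(\nabla\psi)$ and $\beta=0$. We conclude that $u\leq\psi^+$ in $B$.

{\bf Step 3: Condition (c).} If $\psi$ violates the first part of (c) at $x$, apply Step 1 to $\psi+\tau(\rho^2-|\cdot-x|^2)$ in $B(x,\rho)$, with $\tau$ and $\rho$ small. This gives $u(x)>0$. If $\psi$ violates the second part, apply Step 2 to $\psi-\tau(\rho^2-|\cdot-x|^2)$. This gives $u=0$ near $x$. Both conclusions contradict $x\in\Gamma$.

{\bf Step 4: Condition (a).} Let $g(Y)=|Y|^{-\gamma}$, with $\gamma=n/\lambda^2$, so that $\Pm(\nabla^2g)>0$. Let $X\in\om\cap B(0,1/10)$, and rescale so that $X=0$ and $\dist(X,\Gamma)=1$. By Harnack's inequality, the function $\psi=c\,u(0)(g-2^{-\gamma})$ lies below $u$ on the boundary of $\{1/2<|Y|<2\}$. If $u(0)$ were large, Step 1 would give $u>0$ on the unit sphere, which meets $\Gamma$. Hence $u(0)\leq C$. Harnack's inequality and \eqref{eq-c1a} then give $|\nabla u(0)|\leq C$. So $u$ is Lipschitz in $B(0,1/10)$.

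{\bf Step 5: Condition (b).} Suppose, after rescaling, that $u$ is a minimizer near the closure of the unit ball $B$, and that $u\leq s$ in $B$, with $s$ small. Take $\psi=s(2^\gamma-g)$ and $b=\eta A(\nabla\psi)$, where $\eta$ is a smooth cut-off which vanishes for $|Y|\leq1/4$ and equals $1$ for $|Y|\geq1/2$. Then $|b|+|\dv b|\lesssim s^{p-1}$, and $\dv b\leq0$ for $|Y|>1/2$. For small $s$, \eqref{eq-above} holds with $\beta=1/2$, and it gives
\[
0\geq(1/2-Cs^p)\,|\om\cap B(0,1/2)|.
\]
Thus $u=0$ in $B(0,1/2)$. Consequently, $\sup_{B(X,\delta(X)/2)}u\gtrsim\delta(X)$ for every $X\in\om$, and (b) follows from Harnack's inequality.

{\bf Step 6: Exterior Corkscrew points.} Let $x\in\Gamma$, with $B(x,r)\subset B(0,1/10)$. Compare $u$ with its $A$-harmonic replacement in $B(x,r/4)$. By minimality and Lemma \ref{l-adr},
\[
|B(x,r/4)\setminus\om|\geq D\gtrsim r^{n+1}.
\]
By the ADR bounds of the same lemma, the points of $B(x,r/4)$ within distance $tr$ of $\Gamma$ form a set of measure at most $Ctr^{n+1}$. For a small fixed $t$, there is therefore a point $Z\in B(x,r/4)\setminus\om$ with $\dist(Z,\Gamma)>tr$. The ball $B(Z,tr)$ is contained in $B(x,r)$, and is disjoint from $\om$.
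\end{proof}

\end{document}
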